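# Strong solutions for affine processes on positive semidefinite matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conservative affine process on the cone of positive semidefinite $d\times d$ matrices, started at a positive definite matrix, is the pathwise unique strong solution of its natural stochastic equation. No condition beyond admissibility is imposed, so the process may hit the boundary. In particular, the Wishart equation is strongly well posed from positive definite initial values for every degree $\delta\ge d-1$. Some restriction on the initial value is necessary: for $d\ge3$ and $\delta=d-1$, the Wishart equation started at $0$ has no strong solution. For $\delta\ge d+1$ it has one from every initial value. The method also settles pathwise uniqueness for Swart's equation in the unit ball.

## 1. Introduction and results

Let $d\ge2$ and let $\mathbb S^+$ be the cone of real positive semidefinite $d\times d$ matrices. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for Euclidean and Frobenius norms and inner products.

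By Cuchiero, Filipović, Mayerhofer and Teichmann [4] and Mayerhofer [14], a conservative affine process on $\mathbb S^+$ is described by the following data.

- A diffusion parameter $\alpha=Q^\top Q$, where $Q$ is a $d\times d$ matrix.
- A drift $b(x)=b_0+B(x)$. Here $b_0\succeq(d-1)\alpha$, and $B$ is linear with $\langle B(x),u\rangle\ge0$ whenever $x,u\in\mathbb S^+$ are orthogonal.
- A jump kernel $m(d\xi)+\langle x,\mu(d\xi)\rangle$ on $\mathbb S^+\setminus\{0\}$, where $\mathfrak m=m+\operatorname{tr}\mu$ integrates $|\xi|\wedge1$.

Write the jump kernel as $\kappa(x,\xi)\mathfrak m(d\xi)$. Then $0\le\kappa\le1+|x|$ and $\kappa$ is $1$-Lipschitz in $x$. Let $W$ be a $d\times d$ Brownian matrix and $N$ an independent Poisson random measure with intensity $dt\,\mathfrak m(d\xi)\,dq$, $q>0$. By [4, Theorem 2.6] and the equivalence of martingale problems and stochastic equations [11], the affine process is a weak solution of

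$$dX=b(X)\,dt+\sqrt X\,dW\,Q+Q^\top dW^\top\sqrt X+\iint\xi\,1_{\{q\le\kappa(X_-,\xi)\}}\,N(dt,d\xi,dq).\tag{1}$$

Solutions are always required to stay in the state space. The drift satisfies

$$v^\top\big(b(x)-(d-1)\alpha\big)v\ge0\qquad\text{if }x\in\mathbb S^+\text{ and }xv=0.\tag{2}$$

The basic example is Bru's Wishart equation

$$dX=\sqrt X\,dW+dW^\top\sqrt X+\delta I\,dt,\qquad\delta\ge d-1.\tag{3}$$

It has a weak solution, unique in law, from every point of $\mathbb S^+$ [2, 4]. For $\delta<d-1$ it has no global solution from a positive definite matrix [9].

### Previous results

Bru [2] proved strong existence and pathwise uniqueness for (3) when $\delta\ge d+1$ and $X_0\succ0$. Mayerhofer, Pfaffel and Stelzer [15] extended this to a class of jump diffusions with $b_0\succeq(d+1)\alpha$. Both proofs show that the boundary is never reached, so that the coefficients are locally Lipschitz along the path. Graczyk and Małecki [8] proved pathwise uniqueness for the associated eigenvalue systems, which is a different question from uniqueness for the matrix equation.

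Strong stochastic equations are known for affine processes on $\mathbb R_+^m\times\mathbb R^n$ [7]. Friesen, Jin, Kremer and Rüdiger [6, §2.3] state as an open problem whether each affine process on $\mathbb S^+$ is a strong solution of an equation driven by Brownian motions and Poisson random measures.

The same difficulty appears in the equation $dX=-cX\,dt+\sqrt{2(1-|X|^2)}\,dB$ in the closed unit ball. Swart [16] proved pathwise uniqueness for $c\ge1$, and DeBlassie [5] for $c>2(\sqrt2-1)$. Larsson and Pulido [13] added tangential noise under the same threshold. The recent theorem of Xiong and Xu [17] on cyclically catalytic square-root systems also assumes a lower bound on the inward drift.

### New results

**Theorem 1.** *Consider the parameters of any conservative affine process on $\mathbb S^+$. Suppose that $x_0\succ0$, or that $\alpha$ is invertible and $\operatorname{rank}x_0\ge d-1$. Then pathwise uniqueness holds for (1) with $X_0=x_0$. The equation has a strong solution, and this solution is the affine process started at $x_0$.*

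**Theorem 2.** *Let $d\ge3$, $\delta=d-1$ and $X_0=0$. Then pathwise uniqueness fails for (3), and (3) has no strong solution.*

The next theorem uses the squared Bures–Wasserstein distance
$$\Phi(x,y)=\operatorname{tr}x+\operatorname{tr}y-2\|\sqrt x\sqrt y\|_1,$$
where $\|\cdot\|_1$ is the sum of the singular values.

**Theorem 3.** *Let $\delta\ge d+1$. Any two solutions of (3) driven by the same $W$ and started at $x,y\in\mathbb S^+$ satisfy $\mathbb E\,\Phi(X_t,Y_t)\le\Phi(x,y)$. In particular, (3) has a pathwise unique strong solution from every point of $\mathbb S^+$.*

**Theorem 4.** *Let $b$ be Lipschitz, $\Gamma$ an invertible matrix, $A_1,\dots,A_k$ antisymmetric matrices, and $(B,\widehat B)$ a standard Brownian motion. Pathwise uniqueness holds in the closed unit ball for*
$$dX=b(X)\,dt+\sqrt{1-|X|^2}\;\Gamma\,dB+\sum_jA_jX\,d\widehat B^j.$$
*In particular, it holds for Swart's equation for every $c\ge0$.*

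The main tool is Lemma 5. Like Swart and DeBlassie, we follow the difference of a boundary coordinate together with $X-Y$. Like Yamada and Watanabe [18], we take its absolute value. The new step is to smooth this absolute value at the scale "distance to the boundary times $|X-Y|$". This removes the need for a lower bound on the drift.

## 2. Conventions

An *Itô process* $U$, possibly defined only on a stochastic interval, is the sum of a drift $\int b_U\,dt$, a Brownian integral $\int\sigma_U\cdot dW$, and locally absolutely summable jumps $JU_t=U_t-U_{t-}$.

We use the following consequence of the Dambis–Dubins–Schwarz theorem.

**(M)** Almost surely, a continuous local martingale $M$ on $[t_0,\zeta)$ either converges and has finite quadratic variation, or is unbounded both above and below. In the second case $M=o(\langle M\rangle)$.

We sometimes apply Itô's formula to a function that is smooth only near the random limit of a path. We then tacitly restrict to one of countably many events on which the path stays in a given ball after a given rational time.

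*Local uniqueness* holds at $x_*$ if any two solutions started at $x_*$ with the same noise agree almost surely on a time interval of positive length.

Let $X,Y$ have the same initial value and noise, and put $\tau=\inf\{t:X_t\ne Y_t\}$. On $\{\tau<\infty\}$ we have $X_\tau=Y_\tau$, because jumps are determined by left limits and the noise. Conditioning on $\mathcal F_\tau$ gives the **restart principle**: if $X_\tau$ is almost surely a point of local uniqueness on $\{\tau<\infty\}$, then $X=Y$.

Finally, weak existence and pathwise uniqueness imply strong existence and uniqueness in law [12, 18]. So in Theorems 1 and 3 strong existence needs no separate proof.

## 3. An estimate at a square-root boundary

**Lemma 5.** *Let $\Delta$ (vector valued), $z$ and $s$ be bounded Itô processes on $[t_0,\tau)$ with $|z|\le s\le1$. Put $n=(|\Delta|^2+z^2)^{1/2}$. Let $K$ be a constant and $\ell\ge0$ a deterministic, locally bounded function of time. Assume, with $0/0=0$:*

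*(a) $|b_\Delta|\le\ell n$, $\;zb_z\le\ell|z|n$, and $b_s\le\ell$.*

*(b) $|\sigma_s|^2\le\ell s$, $\;|\sigma_z|^2\le\ell(z^2/s+sn^2)$, and $|\sigma_\Delta|^2\le\ell n^2+K|\sigma_z|^2$.*

*(c) The sums $\sum(|J\Delta|+|Jz|)$ and $\sum|Js|$, taken over jumps strictly before $\tau$, have compensators at most $\ell n\,dt$ and $\ell\,dt$ respectively.*

*Then, with $C$ depending only on $K$,*
$$\mathbb E\big[n_t^{1/2};\,t<\tau\big]\le C\exp\Big(C\int_{t_0}^t\ell\Big)\,\mathbb E\big[n_{t_0}^{1/2};\,t_0<\tau\big].$$

*Proof.* Replace $n$ by $(n^2+\eta^2)^{1/2}$. The hypotheses remain true, and we let $\eta\downarrow0$ at the end. Itô's formula gives

$$|\sigma_n|^2\le C(\ell n^2+|\sigma_z|^2),\qquad b_n\le C(\ell n+|\sigma_z|^2/n).\tag{4}$$

By (b), $s|\sigma_z|^2\le2\ell n^2$. Hence $w=sn$ satisfies
$$|\sigma_w|^2\le C\ell nw,\qquad b_w=sb_n+nb_s+\sigma_s\cdot\sigma_n\le C\ell n.$$

Put $G=(z^2+w^2)^{1/2}$ and $G_\theta=(G^2+\theta^2)^{1/2}$. The first-order part of the drift of $G_\theta$ is at most $C\ell n$. The second-order part is
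$$\frac{|w\sigma_z-z\sigma_w|^2}{2G_\theta^3}+\frac{\theta^2(|\sigma_z|^2+|\sigma_w|^2)}{2G_\theta^3}.$$
We have $w^2|\sigma_z|^2\le\ell nwG^2$ and $z^2|\sigma_w|^2\le C\ell nwG^2$. So the first fraction is at most $C\ell n$.

Also $|\sigma_z|^2+|\sigma_w|^2\le C\ell(1+n)G$. So the second fraction is bounded uniformly in $\theta$ and tends to zero pointwise as $\theta\downarrow0$. By dominated convergence, $G$ is an Itô process with

$$b_G\le C\ell n,\qquad\sigma_G=(z\sigma_z+w\sigma_w)/G\quad\text{on }\{G>0\}.\tag{5}$$

If $|z|\le w$, then (b) gives $|\sigma_z|^2\le2\ell n^2$. If $|z|>w$, then $|\sigma_G|\ge|\sigma_z|/\sqrt2-|\sigma_w|$. In both cases
$$|\sigma_z|^2\le C(|\sigma_G|^2+\ell n^2).$$

Let $F=G+\varepsilon n$ with $0<\varepsilon\le1$, so that $\varepsilon n\le F\le3n$. For small $\varepsilon$, the last inequality and (4) give $|\sigma_z|^2\le C(|\sigma_F|^2+\ell n^2)$, with $C$ independent of $\varepsilon$. Then (4) and (5) give
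$$b_F\le C\ell n+C\varepsilon|\sigma_F|^2/F.$$
Fix $\varepsilon$ so that $C\varepsilon\le1/4$. The drift of $\sqrt F$ is then
$$\frac1{2\sqrt F}\Big(b_F-\frac{|\sigma_F|^2}{4F}\Big)\le C\ell\sqrt F.$$

For the jumps, $|JF|\le C(|J\Delta|+|Jz|+n_-|Js|)$ and $|J\sqrt F|\le|JF|/\sqrt{F_-}$. By (c), their compensator also contributes at most $C\ell\sqrt F\,dt$.

Thus $1_{\{t<\tau\}}\sqrt{F_t}\,\exp(-C\int_{t_0}^t\ell)$ is a nonnegative supermartingale. ∎

In the next statement the equation has a closed state space $E$ in a Euclidean space, a locally Lipschitz drift, a diffusion coefficient $\sigma$, and a jump term as in (1). We write $\mathcal L$ for its generator with the jump part omitted.

**Proposition 6.** *Local uniqueness holds at $x_*\in E$ if $\sigma$ is Lipschitz near $x_*$. It also holds if there are a $C^2$ function $p$, with $p\ge0$ on $E$ and $p(x_*)=0$, and a function $g$ with $g(x_*)\ne0$, such that near $x_*$ in $E$ the function $\mathcal Lp$ is Lipschitz, $\sigma^\top\nabla p=\sqrt p\,g$, and*
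$$|\sigma(x)-\sigma(y)|+|g(x)-g(y)|\le C\big(|x-y|+|\sqrt{p(x)}-\sqrt{p(y)}|\big).$$

*Proof.* Let $X,Y$ start at $x_*$. Put
$$\Delta=X-Y,\quad u=p(X),\quad u'=p(Y),\quad\rho=|\sqrt u-\sqrt{u'}|.$$
Let $\tau>0$ be the first time either process leaves a small neighbourhood of $x_*$ or makes a jump larger than a fixed $\varepsilon_0\in(0,1]$.

We have $\sigma_{u-u'}=(\sqrt u-\sqrt{u'})g(X)+\sqrt{u'}(g(X)-g(Y))$. Therefore, before $\tau$,

$$(u+u')\rho^2\le(u-u')^2,\qquad\Big||\sigma_{u-u'}|-\rho|g(X)|\Big|\le C\big(\sqrt{u+u'}\,|\Delta|+|u-u'|\big).\tag{6}$$

A common jump $\xi$ leaves $\Delta$ unchanged and changes $u-u'$ by $O(|\xi||\Delta|)$. Jumps of only one process arrive at rate at most $|\Delta|\,\mathfrak m(d\xi)$, and change $\Delta$ and $u-u'$ by $O(|\xi|)$. Put $\iota=\int_{|\xi|\le\varepsilon_0}|\xi|\,\mathfrak m(d\xi)$. Then

$$\sum\big(|J\Delta|+|J(u-u')|\big)\ \text{ and }\ \sum|J(u+u')|\ \text{ have compensators at most }\ C\iota|\Delta|\,dt\ \text{ and }\ C\iota\,dt.\tag{7}$$

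Take $z=u-u'$ and $s=u+u'$. Since $|g|$ is bounded above and away from zero, (6) gives
$$|\sigma_z|^2\le C(z^2/s+sn^2),\qquad\rho\le C(|\sigma_z|+n).$$
Also $|\sigma_\Delta|\le C(n+\rho)$ and $|\sigma_s|^2\le Cs$. So Lemma 5 applies with constant $\ell$ and gives $X=Y$ before $\tau$.

If $\sigma$ is Lipschitz, apply Lemma 5 with $z=s=0$. ∎

*Proof of Theorem 4.* Take $p(x)=1-|x|^2$. Then $g(x)=(-2\Gamma^\top x,0)$ is nonzero on the sphere, and $\mathcal Lp$ is Lipschitz. By Proposition 6, local uniqueness holds at every point of the ball. Apply the restart principle. ∎

## 4. Proof of Theorem 1

If $\alpha=0$, Proposition 6 applies at every point. Assume from now on that $\alpha\ne0$.

### 4.1. Regular points

Call $x_*$ *regular* if $x_*\succ0$, or if $\ker x_*=\mathbb Rv$ with $\alpha v\ne0$. We claim that local uniqueness holds at regular points. For $x_*\succ0$ the coefficients are locally Lipschitz.

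Let $p=\det$. Near any matrix of rank $d-1$, the smallest eigenvalue is simple, and it equals $p$ times a smooth positive function. Hence
$$\sqrt x=R_1(x)+\sqrt{p(x)}\,R_2(x)$$
with $R_1,R_2$ smooth. Since $\operatorname{adj}(x)\sqrt x=\sqrt{p(x)}\operatorname{adj}(\sqrt x)$, the diffusion coefficient of $p(X)$ is $\sqrt p\,g$, where

$$g(x)=2\operatorname{adj}(\sqrt x)\,Q^\top,\qquad|g|^2=4a,\qquad a(x):=\operatorname{tr}(\alpha\operatorname{adj}x).\tag{8}$$

The function $\mathcal Lp$ is a polynomial. So at every matrix of rank $d-1$ all the hypotheses of Proposition 6 hold, except possibly $g(x_*)\ne0$. That condition is equivalent to $\alpha v\ne0$, which proves the claim.

### 4.2. Points that are not reached

The next lemma is a form of McKean's argument, as used in [2, 15]. For $\alpha=I$ the polynomial identity in its proof appears in [9].

**Lemma 7.** *Let $X$ be an $\mathbb S^+$-valued Itô process of rank at least $d-1$ on $[0,\zeta)$. Suppose it has the Brownian term of (1), drift $\beta_t$, and positive semidefinite jumps. Consider the event that $\zeta<\infty$ and $X_t\to x_*$ as $t\uparrow\zeta$, where $k=\dim\ker x_*\ge2$ and $\alpha$ is positive definite on $\ker x_*$.*

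*(i) If $\beta_t=b(X_t)$, this event is null.*

*(ii) In general, its intersection with $\{k\ge3,\ \beta_t\to(d-1)\alpha\}$ is null.*

*Proof.* Write $p_\varepsilon(x)=\det(x+\varepsilon\alpha)=\sum_jf_j(x)\varepsilon^j$. Let $\mathcal L_0$ be the diffusion generator with constant drift $(d-1)\alpha$. With $R=(x+\varepsilon\alpha)^{-1}$, Itô's formula and $Rx=I-\varepsilon R\alpha$ give
$$\mathcal L_0p_\varepsilon=p_\varepsilon\big[\operatorname{tr}(RxR\alpha)-\operatorname{tr}(Rx)\operatorname{tr}(R\alpha)+(d-1)\operatorname{tr}(R\alpha)\big]=\varepsilon\,\partial_\varepsilon^2p_\varepsilon.$$
Thus $f=f_{k-1}$ satisfies $\mathcal L_0f=k(k-1)f_k$.

For invertible $\alpha$, $f$ is a positive multiple of an elementary symmetric function of the eigenvalues of $\alpha^{-1/2}x\alpha^{-1/2}$. So $f$ is nondecreasing for the order $\preceq$. By continuity this holds for every $\alpha$.

For $x$ near $x_*$, obtain $\bar x$ by setting the $k$ smallest eigenvalues of $x$ to zero, and put $y=x-\bar x$. Let $\Pi$ be the projection on $\ker\bar x$, let $A$ be the pseudoinverse of $\Pi\alpha\Pi$, and put $c=f_k(\bar x)>0$. As $\varepsilon\to0$,
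$$p_\varepsilon(\bar x)=c\,\varepsilon^k+O(\varepsilon^{k+1}),\qquad(\bar x+\varepsilon\alpha)^{-1}=A/\varepsilon+O(1).$$
Hence $f(\bar x)=0$ and $\nabla f(\bar x)=cA$. Using $\bar xA=0$ and $A\alpha A=A$, we obtain
$$f(x)=c\operatorname{tr}(Ay)+O(|y|^2)\asymp|y|,\qquad|\sigma_f|^2=4\operatorname{tr}(x\,\nabla f\,\alpha\,\nabla f)=4cf+O(f^2).$$
Near $\zeta$, the drift of $\log f(X)$ is therefore
$$\frac cf\Big(k(k-1)-2+\langle A,\beta-(d-1)\alpha\rangle\Big)+O(1).$$
In case (i) this is bounded below, by (2) at $\bar x$ and the estimate $b(x)-b(\bar x)=O(f)$. In case (ii) it is also bounded below. The jumps of $\log f(X)$ are nonnegative. So $\log f(X_t)\to-\infty$ would contradict (M). ∎

For singular $\alpha$, put
$$\theta(x)=\min\{v^\top xv:\ v\in\ker\alpha,\ |v|=1\}.$$
Call a time $\tau>0$ *exceptional* if $\theta(X_{\tau-})=0$.

**Lemma 8.** *Let $\alpha\ne0$ be singular and let $X$ solve (1) from $x_0\succ0$. If $\operatorname{rank}\alpha\ge2$, there are almost surely no exceptional times. If $\operatorname{rank}\alpha=1$, then almost surely every exceptional time $\tau$ has the following properties: $X_\tau=X_{\tau-}$, this matrix has rank $d-1$, and $\theta(X_{\tau-t})$ is not $o(t^2)$ as $t\downarrow0$.*

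*Proof.* Fix $T$ and $R$. For $u\in\mathbb S^+$, the equation
$$\psi'=-2\psi\alpha\psi+B^\top(\psi),\qquad\psi_0=u,$$
has a global solution in $\mathbb S^+$ [4, Proposition 5.3]. Since $b_0\succeq(d-1)\alpha$ and the jumps are positive semidefinite, Itô's formula shows that
$$s\mapsto\exp\Big(-\langle\psi_{t-s},X_s\rangle-(d-1)\int_0^{t-s}\langle\alpha,\psi\rangle\Big)$$
is a supermartingale.

Expand $\operatorname{tr}((I+\psi)^{-1}B^\top(\psi))$ in an eigenbasis of $\psi$. The terms involving two different eigenvectors are nonnegative by the condition on $B$, and the others are bounded. Consequently
$$\frac d{dt}\log\det(I+\psi)\ge-2\langle\alpha,\psi\rangle-C.$$
Because $x_0\succ0$, the function $\det(I+\psi)^{(d-1)/2}e^{-\langle\psi,x_0\rangle}$ is bounded on $\mathbb S^+$. Combining these facts gives

$$\mathbb E\,e^{-\langle u,X_t\rangle}\le C\det(I+u)^{-(d-1)/2},\qquad t\le T.\tag{9}$$

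Let $\lambda_2(x)$ be the second smallest eigenvalue of $x$. For $0<\varepsilon,\eta\le\sqrt R$, put
$$A_{\varepsilon,\eta}=\{x\in\mathbb S^+:\ |x|\le R,\ \theta(x)\le\varepsilon^2,\ \lambda_2(x)\le\eta^2\}.$$
Choose an $\varepsilon$-net of the unit sphere of $\ker\alpha$. For each $v$ in this net, choose an $\eta$-net of the unit sphere of $v^\perp$. This gives at most $C\varepsilon^{-(d-1-\operatorname{rank}\alpha)}\eta^{-(d-2)}$ pairs $(v,w)$.

Every $x\in A_{\varepsilon,\eta}$ satisfies $|\sqrt x\,v|\le C\varepsilon$ and $|\sqrt x\,w|\le C\eta$ for one of these pairs. Here we use that the span of the two lowest eigenvectors meets $v^\perp$ nontrivially. Applying (9) to $u=\varepsilon^{-2}vv^\top+\eta^{-2}ww^\top$ yields

$$\mathbb P(X_t\in A_{\varepsilon,\eta})\le C\,\varepsilon^{\operatorname{rank}\alpha}\,\eta.\tag{10}$$

In particular, the predictable set of exceptional times has Lebesgue measure zero. So it contains no atom of $N$, and $X$ does not jump on it.

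Define, along $\varepsilon=1/j$,
$$O_\eta=\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\operatorname{Leb}\{t\le T:X_t\in A_{\varepsilon,\eta}\}.$$
By (10) and Fatou's lemma, $\mathbb EO_\eta\le C\eta$. If $\operatorname{rank}\alpha\ge2$, then $O_\eta=0$ almost surely.

Now work on $\{\sup_{t\le T}|X_t|\le R\}$. For a unit vector $v\in\ker\alpha$, the process $v^\top Xv$ has no Brownian term and has nonnegative jumps. Applying (2) to $(I-vv^\top)x(I-vv^\top)$ gives
$$v^\top b(x)v\ge-C|xv|\ge-C(v^\top xv)^{1/2}.$$
It follows that, simultaneously for all such $v$ and all $\tau\le T$,

$$X_{\tau-}v=0\quad\Longrightarrow\quad v^\top X_{\tau-t}v\le Ct^2\qquad(0<t\le\tau).\tag{11}$$

So an exceptional time $\tau\le T$ forces $O_{\sqrt R}\ge c$, for a constant $c>0$. If also $\operatorname{rank}X_{\tau-}\le d-2$, it forces $O_\eta\ge c$ for every $\eta$. If $\theta(X_{\tau-t})=o(t^2)$, it forces $O_{\sqrt R}=\infty$. The bounds on $O_\eta$ give the remaining assertions. ∎

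Jumps cannot lower the rank. Apply Lemmas 7(i) and 8 at the first time $X_-$ has rank at most $d-2$. They show that, under the hypotheses of Theorem 1, almost surely

$$\operatorname{rank}X_t\ge\operatorname{rank}X_{t-}\ge d-1\qquad\text{for all }t.\tag{12}$$

If $\operatorname{rank}\alpha\ge2$, the path therefore visits only regular points. The restart principle proves Theorem 1 in this case.

### 4.3. The case $\operatorname{rank}\alpha=1$

Now $a(x)$ is a positive multiple of the determinant of the compression of $x$ to $\ker\alpha$. So $a(X)$ has no Brownian term and has nonnegative jumps. Its drift is $a_1(X)$, where $a_1=\langle\nabla a,b\rangle$ is a polynomial.

Call $x_*$ *transversal* if
$$\ker x_*=\mathbb Rv\subset\ker\alpha,\qquad v^\top b(x_*)v=0,\qquad\mathcal La_1(x_*)>0.$$

**Lemma 9.** *(i) Almost surely, $X_\tau$ is transversal at every exceptional time $\tau$.*

*(ii) For each transversal point there is $c_0>0$ such that every solution started there satisfies, almost surely,*
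$$a(X_t)\ge c_0t^2\ \text{ for small }t,\qquad a(X_t)+\det X_t=o(t).$$

*Proof.* In (i), put $x_*=X_\tau$ and let $v$ be a unit vector spanning its kernel. By (2), $v^\top b(x_*)v\ge0$. Strict inequality would make the nonnegative function $v^\top Xv$ strictly increasing just before it vanishes. Hence $v^\top b(x_*)v=0$. In (ii), put $\tau=0$. We first derive an expansion valid in both cases.

The affine function $v^\top b(x)v$ is nonnegative on the face $\{x\in\mathbb S^+:xv=0\}$ and vanishes at its relative interior point $x_*$. So it vanishes on the whole subspace $\{xv=0\}$. On this subspace $\nabla a$ is a multiple of $vv^\top$. Therefore

$$v^\top b(x)v=O(|xv|),\qquad\nabla a(x)=\gamma(x)vv^\top+O(|xv|),\qquad a_1(x)=P(x)\cdot xv,\tag{13}$$

where $\gamma$ and $P$ are polynomial and $\gamma(x_*)>0$.

Let $t$ be small, negative in case (i) and positive in case (ii). Let $j_t$ be the sum of $v^\top(JX)v$ over the interval between $\tau$ and $\tau+t$, and put $\omega_t=(t^2+j_t)^{1/2}$. By the first formula in (13), the supremum $f^*$ of $v^\top Xv$ on this interval satisfies $f^*\le C|t|\sqrt{f^*}+j_t$. Hence $f^*\le C\omega_t^2$.

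By the last formula in (13) and $Qv=0$, the diffusion coefficient of $a_1(X)$ is $O(\omega_t)$ on the interval. So its quadratic variation there is $O(\omega_t^3)$. Brownian paths are locally $2/5$-Hölder, so by time change the increment of its martingale part is $O(\omega_t^{6/5})$.

A jump $\xi$ changes $a_1(X)$ by $O\big(|\xi|\omega_t+|\xi|^{1/2}(v^\top\xi v)^{1/2}\big)$. By Cauchy–Schwarz these changes sum to $o(\omega_t)$. Thus

$$a_1(X_{\tau+t})=ct+o(\omega_t),\qquad c=\mathcal La_1(x_*).\tag{14}$$

In case (i), (11) and (13) give $j_t=O(t^2)$. Integrating (14) gives $a(X_{\tau+t})\le ct^2/2+o(t^2)$. Since $a\asymp\theta$ near $x_*$, Lemma 8 forces $c>0$.

In case (ii), $\sum_{s\le t}|JX_s|$ is dominated for small $t$ by a subordinator without drift. It is therefore $o(t)$ [1, Proposition III.8]. From (13) and (14),
$$a(X_t)=ct^2/2+\gamma(x_*)j_t+o(\omega_t^2).$$
This gives the lower bound. Finally, $a(X_t)+\det X_t\le C\,v^\top X_tv\le C\omega_t^2=o(t)$. ∎

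**Lemma 10.** *Local uniqueness holds at every transversal point $x_*$.*

*Proof.* We use the notation of Proposition 6, with $p=\det$. The estimates (6) and (7) remain valid. By the computation in Lemma 7,
$$\mathcal Lp=\langle\operatorname{adj}x,\ b(x)-(d-1)\alpha\rangle.$$
Near $x_*$ this is nonnegative on the smooth hypersurface $\{p=0\}$, and it vanishes at $x_*$. So its gradient at $x_*$ is parallel to $\nabla p(x_*)$.

Let $\Lambda\ge1$ be large. The constants $C$ below do not depend on $\Lambda$. Choose the neighbourhood of $x_*$ and $\varepsilon_0$ so small that
$$|\mathcal Lp|\le\Lambda^{-2},\qquad|\mathcal Lp(x)-\mathcal Lp(y)|\le\Lambda^{-1}|x-y|+C|p(x)-p(y)|,\qquad\iota\le\Lambda^{-2}.$$
This time put
$$z=(u-u')/t,\qquad s=\Lambda(u+u')/t.$$
Decrease $\tau$ so that on $(0,\tau)$
$$t\le\Lambda^{-2},\qquad s\le1,\qquad c_0t^2\le|g(X)|^2,\qquad|g(X)|^2+|g(Y)|^2\le t.$$
By (8) and Lemma 9(ii), we still have $\tau>0$ almost surely.

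On $(0,\tau)$, Itô's formula gives
$$zb_z\le|z|\Big(\frac{|\Delta|}{\Lambda t}+C|z|\Big),\qquad b_s\le\frac2{\Lambda t},\qquad|\sigma_s|^2\le\Lambda s.$$
The estimates (6), with the upper and lower bounds on $|g(X)|$, give
$$|\sigma_z|^2\le C\Big(\frac{\Lambda z^2}s+\frac{s|\Delta|^2}{\Lambda t}+z^2\Big),\qquad\rho^2\le C\Big(|\sigma_z|^2+\frac{|\Delta|^2}{\Lambda t}+z^2\Big).$$
Recall that $|\sigma_\Delta|\le C(|\Delta|+\rho)$, and note that $1\le\Lambda\le1/(\Lambda t)$. Together with (7), these bounds show that Lemma 5 applies on $[t_0,\tau)$ for each $t_0>0$. It applies with $\ell(t)=C/(\Lambda t)$ and with $K$ independent of $\Lambda$.

Before $\tau$ the coefficients are bounded, so $\mathbb E[|\Delta_t|;t<\tau]\le C\sqrt t$. The drift and jump compensator of $u-u'$ are $O(|\Delta|)$, and $|\sigma_{u-u'}|^2\le t^2$. Hence $\mathbb E[|u_t-u'_t|;t<\tau]\le Ct^{3/2}$, and so $\mathbb E[n_t;t<\tau]\le C\sqrt t$. Lemma 5 now yields
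$$\mathbb E[n_t^{1/2};\,t<\tau]\le C\,(t/t_0)^{C/\Lambda}\,t_0^{1/4}.$$
Take $\Lambda>4C$ and let $t_0\downarrow0$. ∎

By (12) and Lemma 9(i), every point visited by $X$ is regular or transversal. The restart principle completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

In this section $d\ge3$ and $\delta=d-1$. Let $\mathcal M$ be the manifold of matrices in $\mathbb S^+$ of rank $d-1$.

If $x=a^\top a$ with $a\in\mathbb R^{(d-1)\times d}$, the solution from $x$ has the law of $(a+\mathsf B)^\top(a+\mathsf B)$, where $\mathsf B$ is a $(d-1)\times d$ Brownian matrix [2]. Together with (12), this shows that solutions started in $\mathcal M$ stay in $\mathcal M$.

On $\mathcal M$ the square root agrees with a function that is smooth on an open neighbourhood of $\mathcal M$. The solutions therefore form a smooth local flow [10, §4.7]. Its derivative $Z_t$ in a direction $0\ne Z_0\in T_x\mathcal M$ is a nonzero tangent vector, and
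$$dZ=D\,dW+dW^\top D,$$
where $D$ is the derivative of the square root at $X$ in the direction $Z$.

**Proposition 11.** *There is a nonempty open set $\mathcal M_0\subset\mathcal M$ such that, for all $x\in\mathcal M_0$ and $0\ne Z_0\in T_x\mathcal M$,*
$$\mathbb E\int_0^1\frac{|D_t|^2}{|Z_t|^2}\,dt=\infty.$$

### 5.1. Proposition 11 implies Theorem 2

Fix $x\in\mathcal M$. Let $X,Y$ start at $x$ and $2x$, with the same $W$. Put $H=\sqrt X-\sqrt Y$, let $\Delta^\circ$ be the traceless part of $X-Y$, and put $U=|\Delta^\circ|^2$. Then $U_0>0$ and
$$dU=4\operatorname{tr}(\Delta^\circ H\,dW)+(2d+2-4/d)|H|^2\,dt.$$
The squared operator norm of a traceless symmetric matrix is at most $(d-1)/d$ times its squared Frobenius norm. So the drift of $\log U$ is at least
$$\Big(2d+2-\frac4d-\frac{8(d-1)}d\Big)\frac{|H|^2}U=\frac{2(d-1)(d-2)}d\,\frac{|H|^2}U.$$
The constant is positive because $d\ge3$. By (M), $U$ never vanishes. Since $\mathbb E\sup_{t\le T}U_t\le C(1+T)^2$, localization and Jensen's inequality give

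$$\mathbb E\int_0^T\frac{|\sqrt X-\sqrt Y|^2}{|X-Y|^2}\,dt\le C\log(2+T).\tag{15}$$

For distinct $x',y'\in\mathcal M$, let $\Psi(x',y')$ be the left side of (15) for $T=1$ and initial values $x',y'$. Suppose that $x'_k\ne y'_k$ converge to the same point of $\mathcal M_0$. Along a subsequence, $(x'_k-y'_k)/|x'_k-y'_k|$ converges to a unit tangent vector. Smoothness of the flow, Fatou's lemma and Proposition 11 then show that

$$\Psi(x'_k,y'_k)\to\infty.\tag{16}$$

Put $(x_k,y_k)=2^{-k}(X_{2^k},Y_{2^k})$. By scaling and the Markov property, $\mathbb E\Psi(x_k,y_k)$ is the contribution of $[2^k,2^{k+1}]$ to (15). Hence
$$\liminf_k\mathbb E\Psi(x_k,y_k)<\infty.$$

The rescaled triples $(2^{-k}X_{2^kt},\,2^{-k}Y_{2^kt},\,2^{-k/2}W_{2^kt})$ solve (3), whose coefficients are continuous with linear growth. So they are tight, and every limit consists of two solutions from $0$ driven by one Brownian motion.

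Suppose that pathwise uniqueness holds from $0$. Then $(x_k,y_k)$ converges in law to $(\chi,\chi)$, where $\chi=\mathsf B_1^\top\mathsf B_1$. We have $\mathbb P(\chi\in\mathcal M_0)>0$. Skorokhod's representation, (16) and Fatou's lemma give $\mathbb E\Psi(x_k,y_k)\to\infty$, a contradiction.

So pathwise uniqueness fails. By Cherny's theorem [3, Theorem 3.2], uniqueness in law and the existence of a strong solution imply pathwise uniqueness. To apply it, extend the coefficients by zero outside $\mathbb S^+$, so that every solution from $0$ stays in $\mathbb S^+$. It follows that there is no strong solution. ∎

### 5.2. Proof of Proposition 11

Put $S=\sqrt X$, with eigenvalues $0=s_0<s_1\le\dots\le s_{d-1}$ and orthonormal eigenvectors $e_j$. Write $v=e_0$, $e=e_1$ and $r=s_1$. Indices $i,j$ refer to components in this basis; for example $dW_{ij}=e_i^\top dW\,e_j$. A superscript $+$ denotes the pseudoinverse. We have $Z_{00}=D_{00}=0$, and $D_{ij}=Z_{ij}/(s_i+s_j)$ for all other pairs.

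We will condition $X$ to reach rank $d-2$, using Föllmer's measure for a strict local martingale. We then show that a finite expectation in Proposition 11 is incompatible with the noise acting on $Z$.

**Step 1: a submartingale.** Write $\operatorname{adj}X=\nu\nu^\top$, where $\nu=s_1\cdots s_{d-1}\,v$ and the sign is chosen continuously in time. In the Brownian representation, the entries of $\nu$ are signed maximal minors of $a+\mathsf B$. These are harmonic polynomials, so $\nu$ has no drift. First-order perturbation of the eigenvalues and eigenvectors gives
$$d\nu=\operatorname{tr}(S^+dW)\,\nu-S^+dW\,\nu=\sum_kT(f_k)\,dW^\top f_k,\qquad T(f)=\nu(S^+f)^\top-(S^+f)\nu^\top,$$
for any fixed orthonormal basis $(f_k)$. Itô's formula then gives $d\log|\nu|=\langle S^+,dW\rangle$.

Let a dot denote differentiation in the direction $Z$. Then $d\dot\nu=\sum_k\dot T(f_k)\,dW^\top f_k$. The matrices $T(f)$ and $\dot T(f)$ are antisymmetric. So their squared operator norms are at most half their squared Frobenius norms.

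It follows that the local martingale $V=(\nu,\dot\nu)$ satisfies $|\sigma_V^\top V|^2\le\frac12|\sigma_V|^2|V|^2$. Thus $\log|V|$ has nonnegative drift. Consequently
$$L=\log|V|-\log|\nu|=\tfrac12\log(1+|\eta|^2)$$
is a local submartingale, where

$$\eta=\dot\nu/|\nu|=\tfrac12\operatorname{tr}(X^+Z)\,v-X^+Zv.\tag{17}$$

The increment $dW_{00}$ does not move $X$. It moves $Z$ by $(Dvv^\top+vv^\top D)\,dW_{00}$. Since $Dv=S^+Zv$, it moves $\eta$ by $S^+\eta\,dW_{00}$. Therefore

$$\langle\sigma_L,vv^\top\rangle=\frac{\eta^\top S^+\eta}{1+|\eta|^2}\ge\frac{F^2}r,\qquad F:=\frac{e\cdot\eta}{\sqrt{1+|\eta|^2}}.\tag{18}$$

**Step 2: change of measure.** By the Brownian representation, $\mathbb E_x\log|\nu(X_1)|$ is bounded below on $\{x\in\mathcal M:\operatorname{tr}x<1\}$. Let $\mathcal M_0$ be the part of this set where $\log|\nu(x)|$ is strictly smaller than that bound. Fix $x\in\mathcal M_0$ and $Z_0\ne0$.

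For $t\le1$ define
$$h_t=1+\operatorname{tr}X_t+d(d-1)(1-t)-\log|\nu(X_t)|\ \ge\ 1+\tfrac12\operatorname{tr}X_t.$$
This is a local martingale with $\sigma_h=2S-S^+$. By the choice of $\mathcal M_0$, $\mathbb Eh_1<h_0$.

Let $\zeta_m=\inf\{t\le1:h_t\ge m\}$ and $\zeta=\lim_m\zeta_m$. Let $\mathbb Q$ be the law, up to $\zeta$, of $(X,Z)$ when
$$dW=d\widetilde W+h^{-1}\sigma_h\,dt$$
with $\widetilde W$ a Brownian matrix. By Girsanov's theorem, $\mathbb Q$ has density $h_{\zeta_m\wedge1}/h_0$ on $\mathcal F_{\zeta_m\wedge1}$. Hence $\mathbb Q(\zeta_m>1)\le\mathbb Eh_1/h_0<1$. So the event $\mathcal E=\{\zeta\le1\}$ has positive $\mathbb Q$-probability.

*From now on, pathwise statements hold $\mathbb Q$-almost surely on $\mathcal E$ as $t\uparrow\zeta$. Constants may depend on the path.*

Under $\mathbb Q$, $h$ is a time-changed three-dimensional Bessel process, so $h_t\to\infty$. The drift of $X$ is $(d-1)I+h^{-1}(4X-2SS^+)$, which is bounded. Thus $X_t$ has a limit $x_*$, the drift tends to $(d-1)I$, and $\nu\to0$. By Lemma 7(ii), $x_*$ has rank exactly $d-2$.

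In particular $s_2$ stays away from zero, $h=\log(1/r)+O(1)$, and $d\langle h\rangle\sim r^{-2}dt$. A three-dimensional Bessel process $\varrho$ satisfies $\int^\infty e^{-\varrho/2}<\infty$ and $\int^\infty\varrho^{-2}=\infty$. Therefore

$$\int^\zeta r^{-3/2}\,dt<\infty,\qquad\int^\zeta\frac{dt}{r^2h^2}=\infty.\tag{19}$$

Let $\Pi=vv^\top+ee^\top$. This projection is a smooth function of $X$ near $x_*$. By (17),

$$|\eta|\le C\big(r^{-2}|\Pi Z\Pi|+|Z|\big),\qquad r^{-2}|\Pi Z\Pi|\le C(|\eta|+|Z|).\tag{20}$$

**Step 3: consequences of a finite expectation.** Suppose that the expectation in Proposition 11 is finite. The drift and the squared diffusion coefficient of $\log|Z|$ are $O(|D|^2/|Z|^2)$. By the Burkholder–Davis–Gundy inequality, $Z^\sharp=\sup_{t\le1}\big|\log|Z_t|\big|$ is $\mathbb P$-integrable.

Fix $\varepsilon>0$. Let $\vartheta$ be the first time in $[\zeta_m,1]$ at which $\big|\log|Z|\big|\ge\varepsilon h$. Then
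$$\mathbb Q(\vartheta<\zeta)=h_0^{-1}\,\mathbb E[h_\vartheta;\vartheta\le1]\le(\varepsilon h_0)^{-1}\,\mathbb E[Z^\sharp;\zeta_m\le1].$$
The right side tends to zero as $m\to\infty$. This proves

$$|Z|=r^{o(1)}.\tag{21}$$

By (20) and (21), $L/h$ is bounded. If $b_L\ge0$ denotes the $\mathbb P$-drift of $L$, then
$$d(L/h)=h^{-1}b_L\,dt+h^{-1}\langle\sigma_L-L\sigma_h/h,\ d\widetilde W\rangle.$$
So the martingale part of $L/h$ is bounded above. By (M), $L/h$ has finite quadratic variation and converges to some $\gamma\ge0$. Since $\langle\sigma_h,vv^\top\rangle=0$, (18) gives

$$\int^\zeta F^4\,\frac{dt}{r^2h^2}<\infty.\tag{22}$$

**Step 4: nondegeneracy.** We show that eventually

$$|Z|\le C\sqrt{1+|\eta|^2}\le C'\big(r^{-2}|\Pi Z\Pi|+|\Pi Z|\big).\tag{23}$$

If $\gamma>0$, then $|\eta|=r^{-\gamma+o(1)}$, and (23) follows from (20) and (21).

Suppose that $\gamma=0$. Then $|\Pi Z\Pi|\le r^{2-o(1)}$, so eventually

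$$|\Pi D|\le C|\Pi Z|+r^{1/2},\qquad|D|\le C|Z|.\tag{24}$$

Thus $\log|Z|$ has bounded diffusion coefficient and $\mathbb Q$-drift $O(1/r)$. By (19) it converges to a finite limit. The same argument then shows that $Z$ converges to some $Z_*\ne0$. In view of (20), it suffices to exclude $\Pi_*Z_*=0$.

Assume that $\Pi_*Z_*=0$. By (24), $D$ converges to a matrix $D_*\ne0$ with $\Pi_*D_*=0$ and $S_*D_*+D_*S_*=Z_*$. Put $P=\Pi Z$. Its $\mathbb P$-drift is bounded. The differential of $\Pi$ at $x_*$ is $H\mapsto-x_*^+H\Pi_*-\Pi_*Hx_*^+$. So the Brownian term of $P$ is $\Pi_*\,dW^\top K$, up to a coefficient tending to zero, where
$$K=D_*-S_*^+Z_*=-S_*^+D_*S_*\ne0,\qquad\Pi_*K=0.$$

The eigenvalue $r^2$ has Brownian term $2r\,dW_{11}$. Its $\mathbb P$-drift is
$$d-1+\sum_{j\ne1}\frac{r^2+s_j^2}{r^2-s_j^2}=2+o(1).$$
Hence $U=|P|^2+r^2$ has $\mathbb P$-drift $2|K|^2+2+o(1)$, and
$$\sigma_U=2KP^\top+2r\,ee^\top+o(|P|).$$
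The two displayed terms are asymptotically orthogonal, because $e^\top K\to0$. So $|\sigma_U|^2\le(4\max(|K|^2,1)+o(1))U$. The $\mathbb P$-drift of $\log U$ is therefore at least $(2\min(|K|^2,1)-o(1))/U$.

Under $\mathbb Q$ we must add $\langle\sigma_U,\sigma_h\rangle/(Uh)$, where $\sigma_h=-ee^\top/r+O(1)$. The increment $dW_{11}$ does not move $\Pi$, and its coefficient in $P$ has norm at most $2|\Pi D|$. By (24),
$$|\langle\sigma_U,ee^\top\rangle|\le C\big(|P|^2+|P|r^{1/2}+r\big).$$
Since $r\le\sqrt U$, the added drift is $O(r^{-3/2})+O(1/(Uh))$.

As $h\to\infty$, the total $\mathbb Q$-drift of $\log U$ is eventually at least $-Cr^{-3/2}$. This is integrable by (19). But $U\to0$, which contradicts (M). This proves (23).

**Step 5: contradiction.** Near $x_*$, the following are smooth functions of $X$: the product $\pi=s_2\cdots s_{d-1}$, the matrix $R=\sum_{j\ge2}s_j^{-1}e_je_j^\top$, and a rotation $\Omega$ of the range of $\Pi$ by a right angle. Take $e=\Omega v$. Then $|\nu|=\pi r$ and
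$$T(f)=\pi\,(e\cdot f)(ve^\top-ev^\top)+\nu(Rf)^\top-(Rf)\nu^\top.$$
This is a smooth function of $(X,\nu,v)$. We have $|\dot v|\le|\eta|$ and $|\dot\nu|=|\nu||\eta|$. By (23),
$$|T|\le C,\qquad|\dot T|\le C\sqrt{1+|\eta|^2}.$$
Apply Itô's formula to $v=\nu/|\nu|$, $e=\Omega v$ and $\eta=\dot\nu/|\nu|$. Under either measure it gives

$$|\sigma_L|+|\sigma_F|\le C/r,\qquad|b_F|\le C/r^2.\tag{25}$$

We also need a lower bound on $\sigma_F$. By (17), $e\cdot\eta=-Z_{01}/r^2$. The Brownian terms of $v$ and $e$ are
$$-\sum_{j\ge1}e_j\,\frac{dW_{j0}}{s_j}\qquad\text{and}\qquad\sum_{j\ne1}e_j\,\frac{s_j\,dW_{j1}+r\,dW_{1j}}{r^2-s_j^2}.$$
So in $Z_{01}=v^\top Ze$, the coefficient of $dW_{j0}$ for $j\ge1$, and that of $dW_{1j}$ for $j\ge2$, are respectively
$$-\frac{r\,Z_{1j}}{s_j(r+s_j)}\qquad\text{and}\qquad\frac{r\,Z_{0j}}{r^2-s_j^2}.$$
None of these increments moves $r$. Together with (23), this gives
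$$r|\sigma_{e\cdot\eta}|+|e\cdot\eta|\ge c\big(r^{-2}|\Pi Z\Pi|+|\Pi Z|\big)\ge c'\sqrt{1+|\eta|^2}.$$
Now $\sigma_F=\sigma_{e\cdot\eta}/\sqrt{1+|\eta|^2}-F\sigma_L$. Hence $r^2|\sigma_F|^2\ge c-C|F|$ for some $c>0$.

By (25) and $|F|\le1$, the $\mathbb Q$-drift of $F^2/h^2$ is eventually at least
$$\frac{c-C|F|-C/h}{r^2h^2}\ \ge\ \frac{c/2-C'F^4}{r^2h^2}.$$
Its quadratic variation is $O\big(\int dt/(r^2h^2)\big)$. By (19), (22) and (M), $F^2/h^2\to\infty$. This is impossible, because $F^2/h^2\le1$. Since $\mathbb Q(\mathcal E)>0$, the assumption made in Step 3 is false. ∎

## 6. Proof of Theorem 3

The function $\Phi$ is smooth on pairs of positive definite matrices. We compute $\mathcal G\Phi(x,y)$ there, where $\mathcal G$ is the generator of the pair $(X,Y)$.

Put $S=\sqrt x$ and $T=\sqrt y$. Take a singular value decomposition $ST=\sum_im_iu_iv_i^\top$, and define
$$a_i=Su_i,\qquad b_i=Tv_i,\qquad A_i=|a_i-b_i|^2,\qquad U_i=|u_i-v_i|^2.$$
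Then $a_i\cdot b_j=m_i\delta_{ij}$, $Sb_i=m_iu_i$ and $Ta_i=m_iv_i$.

We have $S(\sqrt{m_i}\,u_i-b_i)=\sqrt{m_i}\,(a_i-\sqrt{m_i}\,u_i)$. Since $S\succ0$, it follows that
$$(\sqrt{m_i}\,u_i-b_i)\cdot(a_i-\sqrt{m_i}\,u_i)\ge0.$$
So $\sqrt{m_i}\,u_i$ lies in the closed ball with diameter $[a_i,b_i]$. By symmetry, so does $\sqrt{m_i}\,v_i$. Hence

$$m_iU_i\le A_i.\tag{26}$$

First let $\delta=d$. The pair has the same drift and covariation at $(x,y)$ as
$$\big((S+W)^\top(S+W),\ (T+W)^\top(T+W)\big)$$
has at time zero. Along this process
$$\Phi=|S+W|^2+|T+W|^2-2\|ST+WT+SW^\top+WW^\top\|_1.$$
With $H_{ij}=u_i^\top Hv_j$, the second-order expansion of the nuclear norm is
$$\|ST+H\|_1=\sum_i(m_i+H_{ii})+\sum_{i<j}\frac{(H_{ij}-H_{ji})^2}{2(m_i+m_j)}+O(|H|^3).$$
For $H=WT+SW^\top$, the variance of $H_{ij}-H_{ji}$ per unit time is
$$|u_ib_j^\top+v_ja_i^\top-u_jb_i^\top-v_ia_j^\top|^2=A_i+A_j+m_jU_i+m_iU_j.$$
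Thus, for $\delta=d$,
$$\mathcal G\Phi=d\sum_iU_i-\sum_i\sum_{j\ne i}\frac{A_i+m_jU_i}{m_i+m_j}.$$

To differentiate $\Phi$ in the direction $(I,I)$, perturb $S$ and $T$ by $S^{-1}/2$ and $T^{-1}/2$. The derivative is
$$2d-\sum_i\frac{|a_i|^2+|b_i|^2}{m_i}=-\sum_i\frac{A_i}{m_i}.$$
For general $\delta$ we therefore obtain
$$\mathcal G\Phi=\sum_i\Big[U_i-(\delta-d)\frac{A_i}{m_i}-(A_i-m_iU_i)\sum_{j\ne i}\frac1{m_i+m_j}\Big].$$
By (26), this is nonpositive when $\delta\ge d+1$.

At each time $\varepsilon>0$, both solutions have nonsingular noncentral Wishart laws. They then stay positive definite [2, 15]. So $\Phi(X,Y)$ is a nonnegative local supermartingale on $[\varepsilon,\infty)$, and
$$\mathbb E\Phi(X_t,Y_t)\le\mathbb E\Phi(X_\varepsilon,Y_\varepsilon).$$
Let $\varepsilon\downarrow0$, using the continuity of $\Phi$ and the bound $\Phi(x,y)\le\operatorname{tr}x+\operatorname{tr}y$. Since $\Phi$ vanishes only on the diagonal, pathwise uniqueness follows. ∎

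## 7. Concluding remarks

**There is no comparison principle.** The authors of [6] also ask whether one is available. It fails already for (3), under any coupling. Start $X$ and $Y$ at matrices with $Y_0-X_0=\operatorname{diag}(1,0,\dots,0)$, and suppose that $X\preceq Y$ at all times. Since $\mathbb E(Y_t-X_t)_{22}=0$, we get $Y_{22}=X_{22}$ and then $Y_{12}=X_{12}$. But $d\langle X_{12}\rangle=(X_{11}+X_{22})\,dt$, and likewise for $Y$. So $X_{11}=Y_{11}$, which is false at time zero.

**What is not settled here.** Theorem 1 is complete for positive definite initial values, but we do not classify all singular initial values. In particular, for (3) started at $0$ we leave open the range $d-1<\delta<d+1$ and the case $d=2$, $\delta=1$. Theorem 2 concerns the standard equation with the symmetric square root. It does not exclude a strong equation based on another factorization of the diffusion matrix.
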